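\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\clo}{\mathrm{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{keylem}{Key Lemma}
\newtheorem*{thmone}{Theorem 1}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\begin{document}

\title{On conjugates of commuting circle diffeomorphisms in class $C^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We show that every countable Abelian group acting freely on the circle by $C^2$ diffeomorphisms has a sequence of conjugates that converges to rotations in the $C^2$ topology, and that the same is true in class $C^\infty$. No arithmetic condition is assumed. For each finite $r\geq 3$ the corresponding $C^r$ statement is false, already for a single diffeomorphism. As an application, the spaces of $C^2$ and of $C^\infty$ actions of $\Z^d$ on the circle are connected.

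\section*{Introduction}

By Denjoy's theorem, a $C^2$ circle diffeomorphism with irrational rotation number is topologically conjugate to a rotation. To guarantee a differentiable conjugacy one needs arithmetic conditions, both for one map \cite{He,Yo84,KO} and for several commuting maps \cite{FK}. Without them, one can still ask, as Herman did in \cite[Chapitre VII]{He}, whether the rotation is a limit of conjugates. A group $\Gamma$ of $C^r$ circle diffeomorphisms is called {\em $C^r$ almost reducible} if there are $C^r$ diffeomorphisms $h_n$ such that, for every $g\in\Gamma$, the maps $h_ngh_n^{-1}$ converge to the rotation $R_{\rho(g)}$ in the $C^r$ topology.

Navas proved that free actions of Abelian groups have this property in class $C^1$ \cite{Na14}. In \cite{Na23} he obtained convergence in the $C^{1+bv}$ sense for diffeomorphisms with absolutely continuous derivative, and $C^2$ convergence for $C^2$ actions that are $C^1$ linearizable. The general $C^2$ problem is Question 25 of \cite{Na18}, and it is recorded in \cite{EN} as open even for one diffeomorphism. Higher finite regularities are listed as open in \cite{EM}. In class $C^\infty$, Avila and Krikorian have announced almost reducibility of a diffeomorphism with irrational rotation number (see \cite{FKr}); according to \cite{EN26}, their proof is unpublished. Our goal is to settle the problem in every class $C^r$.

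\begin{mainthm}
Let $r\in\{1,2,3,\ldots,\infty\}$. The assertion ``every countable Abelian group of $C^r$ circle diffeomorphisms acting freely is $C^r$ almost reducible'' is true if and only if $r\in\{1,2,\infty\}$.
\end{mainthm}

The case $r=1$ is the theorem of \cite{Na14}. For $r=2$, the conjugating maps are explicit.

\begin{mainprop}
Let $f$ be a $C^2$ circle diffeomorphism whose rotation number is irrational, with convergents $p_n/q_n$. Let $h_q$ be a circle diffeomorphism whose derivative is proportional to
$$\Big[\prod_{i=0}^{q-1}Df^i\Big]^{1/q}.$$
Then $h_{q_n}\,g\,h_{q_n}^{-1}$ converges to $R_{\rho(g)}$ in the $C^2$ topology for every $C^2$ diffeomorphism $g$ that commutes with $f$.
\end{mainprop}

We now comment on the different parts of these results.

\medskip

\noindent{\bf I.} The maps $h_q$ are those of \cite{Na14,Na23}. What prevented $C^2$ convergence in \cite{Na23} was the lack of control on their size. We will see that, at the times $q=q_n$, the Denjoy--Koksma inequality determines $Dh_q$ up to a bounded factor.

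\medskip

\noindent{\bf II.} The negative part of the Main Theorem follows from the next statement.

\begin{thmone}
Let $3\leq r<\infty$, and let $\alpha$ be an irrational number whose partial quotients satisfy $(r-1)^{-n}\log a_n\to\infty$. Arbitrarily $C^r$ close to $R_\alpha$ there is a $C^r$ diffeomorphism $F$ of rotation number $\alpha$ such that no sequence of conjugates of $F$ by $C^1$ diffeomorphisms converges to a rotation in the $C^r$ topology.
\end{thmone}

For instance, $a_n=2^{n!}$ works for all $r$. The obstruction is the rate of decay of $M_n=\max|F^{q_n}-\id-p_n|$. We will arrange that $M_n\geq\exp(-C(r-1)^n)$. The exponential rate in this bound is preserved by $C^1$ conjugacies, whereas $M_n$ decays faster for all maps of rotation number $\alpha$ that are $C^r$ close enough to $R_\alpha$. Since the asymptotic distortion of $F$ vanishes \cite{Na23}, Theorem 1 gives a negative answer, for the circle and $r\geq3$, to the third question in the Introduction of \cite{EM}.

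\medskip

\noindent{\bf III.} The same construction is used to prove the positive result in class $C^\infty$. For every irrational $\alpha$, it provides a finitely differentiable map $F$ near $R_\alpha$ whose closest returns are essentially as large as its regularity allows. This leaves enough room to approximate $F$ by conjugates of any smooth diffeomorphism of rotation number $\alpha$. We obtain in this way the statement announced by Avila and Krikorian. Groups of higher rank require another argument. There, Dirichlet's principle gives a short word close to the identity, whose displacement serves as an almost invariant vector field. Playing the arithmetic of one element against that of the others is in the spirit of Fayad and Khanin \cite{FK}.

\medskip

\noindent{\bf IV.} The Main Theorem supplies the case that was missing in the work of Bonatti and Eynard-Bontemps \cite{BE} and of Eynard-Bontemps and Navas \cite{EN} on spaces of actions. (For earlier results under arithmetic conditions, see \cite{FK,Be}.)

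\begin{cor}
For $r\in\{2,\infty\}$ and every $d\geq1$, the space of $C^r$ actions of $\Z^d$ on the circle is connected.
\end{cor}

\begin{proof}
If all rotation numbers are rational, then the action lies in the connected component of the trivial one. This is contained in \cite[Theorem B]{BE} for $r=\infty$ and in \cite{EN} for $r=2$. Otherwise some element is minimal. It preserves the fixed point set of every other element, so the image of $\Z^d$ acts freely. The closure of the conjugacy class of the action is connected, and by the Main Theorem it contains an action by rotations. The latter is joined to the trivial action by a path.
\end{proof}

We also obtain the $C^2$ counterpart of \cite[Corollary 1]{Na23}, by the same argument. Theorem 1 shows that it has no $C^r$ counterpart for $3\leq r<\infty$.

\begin{cor}
If $f,g$ are $C^2$ circle diffeomorphisms with the same irrational rotation number $\alpha$, then $g$ is a $C^2$ limit of conjugates of $f$.
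\end{cor}

\begin{proof}
The closure of the conjugacy class of $f$ contains $R_\alpha$, hence all its smooth conjugates. By Yoccoz's theorem \cite[Chapitre III]{Yo95}, these are dense among smooth diffeomorphisms of rotation number $\alpha$. Finally, $g$ is a $C^2$ limit of such diffeomorphisms: smooth it, and restore the rotation number by composing with a small rotation.
\end{proof}

\noindent{\bf V.} In one respect our conclusion is weaker than that of \cite{Na23}. We produce sequences of conjugates, and we do not know whether they can be replaced by continuous paths that converge in the $C^2$ or the $C^\infty$ topology.

\medskip

The estimates used throughout are collected in \S\ref{s-key}. The Main Proposition is proved in \S\ref{s-C2}, and Theorem 1 in \S\ref{s-finite}. In \S\ref{s-main} we treat the smooth case and complete the proof of the Main Theorem. All diffeomorphisms preserve orientation.

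\section{Distortion estimates and a key lemma}
\label{s-key}

\subsection{Notation and classical facts}

We identify diffeomorphisms of $\clo=\R/\Z$ with lifts to the line whenever convenient. We write $\|u\|_k=\max_{i\leq k}\sup|D^iu|$, and
$$\cN g=D\log Dg,\qquad \cS g=D\cN g-\tfrac12(\cN g)^2 .$$
Since $g-\id-\rho(g)$ vanishes somewhere, $g$ is $C^r$ close to $R_{\rho(g)}$ as soon as $\|Dg-1\|_{r-1}$ is small.

Let $f$ be a $C^r$ diffeomorphism, $r\geq2$, with irrational rotation number $\alpha$ and invariant probability measure $\mu$. Let $a_n$ and $p_n/q_n$ be the partial quotients and the convergents of $\alpha$. Put
$$\alpha_n=|q_n\alpha-p_n|,\qquad f_n=f^{q_n}-p_n,\qquad m_n=|f_n-\id|,\qquad M_n=M_n(f)=\max m_n .$$
Let $I_n(x)$ be the interval with endpoints $x$ and $f_n(x)$. Given an integer $L\geq1$, let $W_L(x)$ be the interval with endpoints $f_n^{\pm L}(x)$. The {\em rescaled coordinate at $x$} is given by $\ell_x(z)=x+m_n(x)z$.

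The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve constants that never depend on $n$, on the points or on the iterates considered. They may depend on $L$, on orders of differentiation and on the diffeomorphisms fixed at the outset. In (D3), Lemma \ref{l-yoccoz} and Proposition \ref{p-upper} below, they depend on $f$ only through an upper bound for $\|\log Df\|_{r-1}$.

We use the following standard facts of Denjoy's theory \cite{He}, where $V=\var(\log Df)$.

\begin{itemize}
\item[(D1)] One has $\frac1{2q_{n+1}}<\alpha_n<\frac1{q_{n+1}}$, $\ \alpha_n=a_{n+2}\alpha_{n+1}+\alpha_{n+2}$, and $\mu(I_n(x))=\int m_n\,d\mu=\alpha_n$. For $0\leq i<q_{n+1}$, the intervals $f^i(I_n(x))$ have disjoint interiors in $\clo$, and the intervals $f^i(W_1(x))$ cover $\clo$.

\item[(D2)] One has $\big|\sum_{i<q_n}\phi\circ f^i-q_n\int\phi\,d\mu\big|\leq\var(\phi)$ (Denjoy--Koksma), and $|\log Df_n|\leq V$.

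\item[(D3)] For $x'\in W_L(x)$ and $|j|\leq Lq_{n+1}$, one has $m_n(x')\asymp m_n(x)$ and
$$Df^j(x')\asymp\frac{m_n(f^j(x))}{m_n(x)},\qquad \sum_{|i|\leq Lq_{n+1}}m_n(f^i(x))\lesssim1,\qquad \int_{\clo}\frac{dx}{m_n}\asymp q_{n+1}.$$

\item[(D4)] One has $M_{n+1}\leq M_n<1$ and $M_{n+2}\leq M_n/(1+e^{-V})$.
\end{itemize}

We also need three inequalities from calculus.

\begin{itemize}
\item[(I1)] (Lagrange interpolation.) Suppose that an interval of length $\asymp\sigma$ contains $k$ points, at mutual distances $\gtrsim\sigma$, at which $|u|\leq\delta$. Then $\sigma^i|D^iu|\lesssim\delta+\sigma^k\sup|D^ku|$ on this interval, for $0\leq i\leq k$.

\item[(I2)] (Hadamard.) On the circle, $\|u\|_k\lesssim\|u\|_0^{1-k/l}\|u\|_l^{k/l}$ for $k\leq l$.

\item[(I3)] (Glaeser.) If $u\geq0$ on $\R$, then $|Du|^2\leq2u\sup|D^2u|$. If $u\geq0$ and $\|u\|_2\lesssim1$ on an interval, then $|Du|^2\lesssim u$ at distance $\gtrsim1$ from its endpoints.
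\end{itemize}

The next lemma is due to Yoccoz \cite{Yo84}. We include the proof because the uniformity of the constants matters for us.

\begin{lem}\label{l-yoccoz}
If $r\geq3$ then, for $|j|\leq Lq_{n+1}$ and $1\leq k\leq r-1$,
$$|D^k\log Df^j|\lesssim\big(M_n^{1/2}/m_n\big)^k\qquad\mbox{and}\qquad|\log Df_n|\lesssim M_n^{1/2}.$$
\end{lem}

\begin{proof}
We assume $j\geq0$, the other case being symmetric. From (D3) and
\begin{equation}\label{e-schwarz}
\cS f^j=\sum_{i<j}(\cS f\circ f^i)\,(Df^i)^2
\end{equation}
we get $|\cS f^j|\lesssim M_n/m_n^2$. At a point where $|\cN f^j|$ is maximal, $(\cN f^j)^2=2|\cS f^j|$. Hence $\|\cN f^j\|_0\lesssim M_n^{1/2}/\min m_n$. This proves the case $k=1$ on $W_1(x_0)$, where $x_0$ minimizes $m_n$. Every point is of the form $f^i(x)$ with $x\in W_1(x_0)$ and $0\leq i<q_{n+1}$. So the case $k=1$ follows everywhere from (D3) and the identity $(\cN f^j\circ f^i)\,Df^i=\cN f^{i+j}-\cN f^i$.

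Let $k\geq2$, and assume the estimate for smaller orders. Then $|D^bf^i|\lesssim Df^i\,(M_n^{1/2}/m_n)^{b-1}$ for $1\leq b\leq k$. By (\ref{e-schwarz}), $D^{k-2}\cS f^j$ is a fixed linear combination of sums
$$\sum_{i<j}(D^c\cS f\circ f^i)\,D^{b_1}f^i\cdots D^{b_{c+2}}f^i,\qquad b_l\geq1,\quad b_1+\cdots+b_{c+2}=k.$$
Since $\sum_i(Df^i)^{c+2}\lesssim M_n^{c+1}/m_n^{c+2}$, each of these is $O(M_n^{(k+c)/2}/m_n^k)$. We conclude by differentiating $k-2$ times the equality $D\cN f^j=\cS f^j+\frac12(\cN f^j)^2$.

Finally, $\log Df_n$ vanishes at some point $x_1$, so it is $O(M_n^{1/2})$ on $W_1(x_1)$. This extends to the whole circle because $\log Df_n\circ f^i-\log Df_n=\log Df^i\circ f_n-\log Df^i=O(M_n^{1/2})$ for $0\leq i<q_{n+1}$.
\end{proof}

We rephrase this in a coordinate in which all the intervals $I_n(x)$ have comparable lengths.

\begin{lem}\label{l-coord}
Let $k\geq1$ and $r\geq k+2$. Let $y$ be a primitive of $1/m_n$, and let $\sigma=M_n^{1/4}$. Then $|D^iy|\lesssim m_n^{-i}$ for $1\leq i\leq k+1$. Moreover:
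\begin{itemize}
\item[(i)] Let $g$ be either an iterate $f^j$ with $|j|\leq Lq_{n+1}$ or a fixed $C^r$ diffeomorphism commuting with $f$. Then $\|\log Dg\|_k\lesssim1$ in the coordinate $\sigma y$, and a fortiori in the coordinate $y$.
\item[(ii)] In the coordinate $\sigma y$, one has $f_n=\id\pm\sigma v$, with $v\asymp1$ and $\|v\|_k\lesssim1$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{l-yoccoz}, $|Dm_n|\lesssim\sigma^2$ and $|D^im_n|\lesssim(\sigma^2/m_n)^{i-1}$ for $2\leq i\leq r$. Thus $|D^im_n|\lesssim\sigma^im_n^{1-i}$ for $i\leq r$, which gives the bounds on $y$. Let $\lambda_x(z)=\ell_x(z/\sigma)$. On $\lambda_x^{-1}(W_2(x))$, the function $b=m_n\circ\lambda_x/m_n(x)$ is $\asymp1$ and has bounded derivatives, and $D(\sigma y\circ\lambda_x)=1/b$.

At the origin, $\lambda_{g(x)}^{-1}\,g\,\lambda_x$ has first derivative $\asymp1$ and bounded derivatives up to order $k+1$. For $g=f^j$, this follows from (D3) and Lemma \ref{l-yoccoz}. For a fixed $g$, it follows from $m_n\circ g\asymp m_n$ and $m_n/\sigma\leq1$. This proves (i). Item (ii) follows from the formula
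$$v\circ(\sigma y)\circ\lambda_x(z)=\int_0^1\frac{b(z)\,d\theta}{b(z\pm\theta\sigma b(z))}. \qedhere$$
\end{proof}

\subsection{Maps commuting with a map close to the identity}

The following lemma says that a map close to the identity, with displacement of uniform size, almost linearizes all maps of bounded size that commute with it.

\begin{keylem}
Let $K\geq1$ and $0<\sigma\leq1$. Let $A=\id\pm\sigma v$ be a diffeomorphism of $\R$ with $v\asymp1$ and $\|v\|_{2K}\lesssim1$. There is a diffeomorphism $t$ of $\R$ with
$$\|\log Dt\|_{2K}\lesssim1\qquad\mbox{and}\qquad t\circ A-t=\pm\sigma\,(1+O(\sigma^{2K})),$$
such that every diffeomorphism $g$ commuting with $A$ and satisfying $\|\log Dg\|_{2K}\lesssim1$ also satisfies
$$\|D(t\,g\,t^{-1})-1\|_K\lesssim\sigma^K .$$
The constants do not depend on $\sigma$. Every period of $v$ is a period of $Dt$, and $t$ is smooth if $v$ is.
\end{keylem}

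\begin{proof}
We treat the sign $+$. Write $x_\theta=x+\theta\sigma v(x)$. Define $w_0=1$ and
$$e_j(x)=\frac1\sigma\int_x^{A(x)}w_j=v(x)\int_0^1w_j(x_\theta)\,d\theta,\qquad w_{j+1}=\frac{w_j}{e_j}.$$
For $j\leq2K$, these functions are $\asymp1$ and bounded in $C^{2K}$. Moreover,
$$e_{j+1}(x)-1=v(x)\int_0^1w_j(x_\theta)\Big[\frac1{e_j(x_\theta)}-\frac1{e_j(x)}\Big]\,d\theta,$$
so that $\|e_{j+1}-1\|_k\lesssim\sigma\|e_j-1\|_{k+1}$ for $k<2K$. Therefore $e=e_{2K}$ equals $1+O(\sigma^{2K})$. Let $t$ be a primitive of $w_{2K}$, so that $t\circ A-t=\sigma e$.

Given $g$, let $u=D(t\circ g-t)$. Then $\|u\|_{2K}\lesssim1$ and, by commutativity,
$$\int_x^{A(x)}u=\sigma\,\big(e(g(x))-e(x)\big)=O(\sigma^{2K+1}).$$
Thus every interval $[x,A(x)]$ contains a point where $u=O(\sigma^{2K})$. Choosing such points in every other fundamental domain of $A$, we deduce from (I1) that $|D^iu|\lesssim\sigma^{2K-i}$. This suffices, because $D(tgt^{-1})-1=(u/Dt)\circ t^{-1}$.
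\end{proof}

\section{On $C^2$ conjugates}
\label{s-C2}

In this section $f$ is only of class $C^2$. Let $U\psi=(\psi\circ f)\,Df$. As in \cite{Na23}, we rely on the theorem of Herman and Katok that $f$ is ergodic with respect to the Lebesgue measure \cite{He,KH}. The passage to a limit measure below is close to arguments of \cite{DY,NT}.

\begin{lem}\label{l-mean}
If $\psi$ is continuous and has zero Lebesgue mean, then $m_n\sum_{i<q_{n+1}}U^i\psi$ converges uniformly to zero.
\end{lem}

\begin{proof}
Given any points $x_n$, we must show that $\int\psi\,d\nu_n\to0$, where
$$\nu_n=m_n(x_n)\sum_{i<q_{n+1}}Df^i(x_n)\,\delta_{f^i(x_n)}.$$
The mass of the $i$-th atom is comparable to the length of $f^i(I_n(x_n))$. These intervals have disjoint interiors, and their lengths tend to zero. Hence the masses of the $\nu_n$ are bounded, and every weak limit $\nu$ has a bounded density $\xi$. For continuous $\phi$, (D2) gives
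$$\int(U\phi-\phi)\,d\nu_n=m_n(x_n)\,(U^{q_{n+1}}\phi-\phi)(x_n)\longrightarrow0.$$
Thus $\int\phi\cdot\xi\circ f^{-1}\,dx=\int\phi\,\xi\,dx$ for all $\phi$. By ergodicity $\xi$ is constant, so $\int\psi\,d\nu=0$.
\end{proof}

\begin{proof}[Proof of the Main Proposition]
Let $q=q_{n+1}$ and $h=h_q$. By (D3), up to an additive constant,
$$\log Dh=\frac1q\sum_{i<q}\log m_n\circ f^i-\log m_n+O(1).$$
Now $\var(\log m_n)=\int|Df_n-1|/m_n\lesssim q$. By the Denjoy--Koksma inequality, the average on the right differs from a constant by $O(1)$. Since $\int Dh=1$ and $\int dx/m_n\asymp q$, we conclude that
$$Dh\asymp\frac1{q\,m_n}.$$
If $g$ commutes with $f$, then
$$\log D(hgh^{-1})\circ h=\frac1q\sum_{i<q}\big[\log D(f^ig)-\log Df^i\big]=\frac1q\sum_{i<q}\log Dg\circ f^i .$$
Differentiating, we obtain
$$\big|\cN(hgh^{-1})\circ h\big|=\frac1{q\,Dh}\Big|\sum_{i<q}U^i(\cN g)\Big|\lesssim m_n\Big|\sum_{i<q}U^i(\cN g)\Big|.$$
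As $\cN g$ has zero mean, this tends uniformly to zero by Lemma \ref{l-mean}. Since $\log D(hgh^{-1})$ vanishes somewhere, $C^2$ convergence follows.
\end{proof}

\section{On diffeomorphisms of finite regularity}
\label{s-finite}

\subsection{An upper bound for closest returns}

Inequalities of the following type are central to linearization theory \cite{He,Yo84,KO,KT}; the one in \cite{Yo84} has the exponent $(r-1)/2$. We need the exponent $r-2$, with no loss at all.

\begin{prop}\label{p-upper}
If $f$ is of class $C^r$, $3\leq r<\infty$, and has irrational rotation number, then
$$M_{n+1}\lesssim M_n\Big(\frac1{a_{n+2}}+M_n^{r-2}\Big).$$
\end{prop}

\begin{proof}
Fix $x$. Write $M=M_n$, $x_i=f^i(x)$ and $d_i=m_n(x_i)$. For $0\leq j\leq q_{n+1}$, consider the map $\varphi_j=\ell_{x_j}^{-1}f^j\ell_x$ on $\ell_x^{-1}(W_L(x))$. There, $\varphi_j$ and $D\varphi_j$ are bounded, and $|\cN\varphi_j|\lesssim M^{1/2}$. Call a function {\em $\delta$-polynomial} if it differs by $O(\delta)$ from a polynomial whose degree is bounded in terms of $r$ only (in particular, independently of $L$). For $\delta\leq1$, products and primitives of bounded $\delta$-polynomial functions are $\delta$-polynomial.

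We claim that all the $\cN\varphi_j$ are $M^{k/2}$-polynomial for $k=1,\ldots,2r-4$. This is clear for $k=1$. Assume it for some $k$, and let $\delta=M^{k/2}$. Expanding the exponential in $D\varphi_j=D\varphi_j(0)\exp\int_0^z\cN\varphi_j$ to order $2r$, we see that $D\varphi_j$ and $\varphi_j$ are $\delta$-polynomial. By (\ref{e-schwarz}),
$$\cS\varphi_j=\sum_{i<j}d_i^2\,\cS f(x_i+d_i\varphi_i)\,(D\varphi_i)^2 .$$
In each term, replace $\cS f$ by its Taylor polynomial of degree $r-4$ at $x_i$ (by zero if $r=3$). The total error is $\lesssim\sum d_i^{r-1}\lesssim M^{r-2}$. What remains is $M\delta$-polynomial, because $\sum d_i^2\lesssim M$. Also, $(\cN\varphi_j)^2$ is $M^{1/2}\delta$-polynomial. Integrating $D\cN\varphi_j=\cS\varphi_j+\frac12(\cN\varphi_j)^2$, we obtain the claim for $k+1$, provided $k+1\leq2r-4$.

Consequently, the $\varphi_j$ are $M^{r-2}$-polynomial. The map $\ell_x^{-1}f_{n+1}\ell_x$ is the composition of $\varphi_{q_{n+1}}$ with an affine map of slope $\asymp1$. Hence
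$$\frac{m_{n+1}\circ\ell_x}{m_n(x)}=P+O(M^{r-2}),$$
where $P$ is a polynomial of degree less than some $l=l(r)$. Take $L=l+1$. By (D1), $I_n(x)$ contains $a_{n+2}$ intervals of the form $I_{n+1}(x')$ with disjoint interiors. So $m_{n+1}(x')\leq m_n(x)/a_{n+2}$ for some $x'\in I_n(x)$. By (D2), the same holds, up to a constant, at the points $f_n^i(x')$, $0\leq i<l$. In the rescaled coordinate these points are at mutual distances $\gtrsim1$, and $|P|\lesssim1/a_{n+2}+M^{r-2}$ at each of them. By (I1), $|P(0)|$ obeys the same bound. Since $x$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Extremal diffeomorphisms}

We next show that the preceding bound is essentially attained, for every rotation number.

\begin{prop}\label{p-model}
Let $\alpha$ be irrational, $s\geq3$ an integer and $\eps>0$. There exist a $C^s$ diffeomorphism $F$ of rotation number $\alpha$ with $\|F-R_\alpha\|_s\leq\eps$, and numbers $0<\Sigma_n\leq M_n(F)$, such that for all large $n$,
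$$\Sigma_{n+1}\gtrsim\Sigma_n\,\max\Big\{\frac1{a_{n+2}},\ 2^{-n}\Sigma_n\Big\}^{s-2}.$$
\end{prop}

\begin{proof}
We may assume $\eps\leq1/2$. All the maps below lie within $C^s$ distance $\eps$ of $R_\alpha$, so the constants are uniform. For such a map $G$ of rotation number $\alpha$, put $q=q_{n+1}$ and
$$J_i=G^i(I_n(0))\quad(0\leq i<q),\qquad\Sigma_n(G)=\sum_{i<q}|J_i|^{s-1}.$$
Then $\Sigma_n(G)\leq M_n(G)^{s-2}\leq M_n(G)$ and, by (D1) and (D3),
\begin{equation}\label{e-sigma}
\Sigma_n(G)\asymp\int_{\clo}m_n^{s-2}\,dx .
\end{equation}
Each $J_i$ is covered by $a_{n+2}+1$ intervals of the form $I_{n+1}(x)$, so $\int_{J_i}dx/m_{n+1}\lesssim a_{n+2}$. By Jensen's inequality, $\int_{J_i}m_{n+1}^{s-2}\gtrsim|J_i|^{s-1}/a_{n+2}^{s-2}$. Thus $\Sigma_{n+1}(G)\gtrsim\Sigma_n(G)/a_{n+2}^{s-2}$ for every $G$, and only the second term of the maximum needs to be arranged.

We start from $R_\alpha$ and make one perturbation for each $n\geq n_0$, where $n_0$ is large. Step $n$ replaces the current map $G$ by a map $G'$ of rotation number $\alpha$ that equals $G$ outside the interiors of the $J_i$ and satisfies
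\begin{equation}\label{e-step}
\|G'-G\|_s\lesssim2^{-n},\qquad\Sigma_{n+1}(G')\gtrsim\theta^{s-2}\,\Sigma_n(G),\qquad\mbox{where }\theta=2^{-n}\Sigma_n(G).
\end{equation}
The points $G^j(0)$, $0\leq j<q_n+q_{n+1}$, are endpoints of the $J_i$. They are therefore left unchanged by this step and by all later ones, and so is $\Sigma_n$. For large $n_0$, the limit $F$ and the numbers $\Sigma_n=\Sigma_n(F)$ are then as required.

We describe step $n$ assuming that $G^q-p_{n+1}>\id$; otherwise, reverse the signs. Identify each $J_i$ affinely with $[0,1]$. Fix smooth functions $\beta_+,\beta_-\geq0$, supported in $(0,1/2)$ and $(1/2,1)$, and equal to $1$ on $[0.1,0.4]$ and $[0.6,0.9]$, respectively. For $b\in[0,1]$, let
$$G_b=G+2^{-n}|J_i|^s\,(\beta_+-b\beta_-)\ \mbox{ on each }J_i,\qquad G_b=G\ \mbox{ elsewhere}.$$
Then $\|G_b-G\|_s\lesssim2^{-n}$. On $J_0$ we have $G_b^q=G^q\circ E_b$, where $E_b$ is the composition of the maps $G^{-i-1}G_bG^i$, $0\leq i<q$. In the coordinate $[0,1]$, the $i$-th of these moves $x$ by
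$$2^{-n}|J_i|^{s-1}(\beta_+-b\beta_-)(G^i(x))$$
times a positive factor $\asymp1$. For large $n_0$, the total displacement is $O(\theta)<0.01$, and by Lemma \ref{l-yoccoz} and (D4), each $G^i\colon J_0\to J_i$ reads as a map within $0.01$ of the identity. Hence, for a constant $c>0$,
$$E_b\geq\id+c\,\theta\ \mbox{ on }[0.2,0.3]\ \mbox{ for all }b,\qquad E_1\leq\id-c\,\theta\ \mbox{ on }[0.7,0.8].$$

Note that $\rho(G_0)\geq\alpha$, since $G_0\geq G$. If $\rho(G_1)\leq\alpha$, choose $b$ with $\rho(G_b)=\alpha$ and let $G'=G_b$. The function $m_{n+1}$ of $G'$ is then at least $c\,\theta|J_0|$ on $[0.2,0.3]$. If $\rho(G_1)>\alpha$, let $G'=G$. In this case $G^q\circ E_1-p_{n+1}>\id$ on $J_0$, so $m_{n+1}\geq c\,\theta|J_0|$ on $E_1([0.7,0.8])$.

In both cases, $m_{n+1}\gtrsim\theta|J_0|$ on a definite proportion of $J_0$. Applying the iterates of $G'$ and (D3), we get $m_{n+1}\gtrsim\theta|J_i|$ on a definite proportion of each $J_i$. By (\ref{e-sigma}), this yields (\ref{e-step}).
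\end{proof}

\subsection{Failure of almost reducibility}

\begin{proof}[Proof of Theorem 1]
Let $F$ be given by Proposition \ref{p-model} with $s=r$. The numbers $\zeta_n=-\log\Sigma_n$ satisfy $\zeta_{n+1}\leq(r-1)\zeta_n+O(n)$. Hence there is $C_0$ such that
\begin{equation}\label{e-lower}
-\log M_n(F)\leq\zeta_n\leq C_0\,(r-1)^n .
\end{equation}
Suppose that conjugates $g=hFh^{-1}$, with $h$ of class $C^1$, accumulate on a rotation in the $C^r$ topology. This rotation must be $R_\alpha$. Put $\xi_n=-\log M_n(g)$. By Proposition \ref{p-upper}, there is $C_1>0$ such that, whenever $\|g-R_\alpha\|_r\leq1/2$,
$$\xi_{n+1}\geq\min\{\log a_{n+2},\ (r-1)\,\xi_n\}-C_1\qquad\mbox{for all }n.$$
Choose $n_1$ such that $\log a_{n+1}\geq(C_0+1)(r-1)^n+2C_1$ for all $n\geq n_1$. Since $M_{n_1}(R_\alpha)=\alpha_{n_1}<1/a_{n_1+1}$, we can fix $g$ so close to $R_\alpha$ that
$$\xi_n\geq(C_0+1)(r-1)^n+C_1$$
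holds for $n=n_1$. As $r-1\geq2$, it then holds for all $n\geq n_1$, by induction. But $M_n(g)\geq M_n(F)\min Dh$, so this contradicts (\ref{e-lower}) for large $n$.
\end{proof}

\section{Proof of the Main Theorem}
\label{s-main}

If an Abelian group $\Gamma$ acts freely, then $\rho$ embeds it in $\R/\Z$. By a diagonal argument, we may assume that $\Gamma$ is finitely generated. Its torsion subgroup $\Gamma_0$ is then finite, and it becomes a group of rotations after conjugacy by a map of derivative $\frac1{|\Gamma_0|}\sum_{g\in\Gamma_0}Dg$. This settles the case where $\Gamma$ is finite. If $\Gamma$ is infinite, it contains an element of irrational rotation number, and the case $r=2$ follows from the Main Proposition.

In view of \cite{Na14} and Theorem 1, only the smooth case remains. From now on, $\Gamma$ is an infinite, finitely generated Abelian group of $C^\infty$ diffeomorphisms acting freely, and $r\geq2$ is a fixed integer. It suffices to find smooth conjugacies that bring the generators arbitrarily $C^r$ close to rotations. By Denjoy's theorem, the lifts of the elements of $\Gamma$ form a group that is topologically conjugate to a group of translations. In particular, they preserve $\mu$, and $g\leq g'$ if and only if $\rho(g)\leq\rho(g')$.

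\subsection{Groups of rank one}

If $\Gamma$ has rank one, we pass to the circle $\clo/\Gamma_0$, since conjugacies on it lift to maps commuting with $\Gamma_0$. We may thus assume that $\Gamma$ is generated by one diffeomorphism.

The next lemma is a localized version of Yoccoz's density theorem \cite{Yo95}. It confines the failure of linearizability to a small interval, which can be placed anywhere.

\begin{lem}\label{l-closing}
Let $K\geq1$, and let $f$ be a $C^{8K+2}$ diffeomorphism with irrational rotation number $\alpha$. Let $T=1/\alpha_n$. For every large $n$ and every $x_0$, there is a $C^K$ diffeomorphism $\tau$ of $\R$, with $\tau(x_0)=0$ and $\tau(x+1)=\tau(x)+T$, such that:
\begin{itemize}
\item[(i)] $D\tau\asymp1/m_n$ and $|D^i\tau|\lesssim m_n^{-i}$ for $1\leq i\leq K$;
\item[(ii)] $\tau f\tau^{-1}=e\circ R_{T\alpha}$, where $\|e-\id\|_K\lesssim M_n^K$ and $e=\id$ outside $[-C,C]+T\Z$, for a constant $C$.
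\end{itemize}
\end{lem}

\begin{proof}
Write $q=q_{n+1}$, $M=M_n$ and $W_L=W_L(x_0)$. Apply the Key Lemma, with $4K$ in place of $K$, to $f_n$ in the coordinate $\sigma y$ of Lemma \ref{l-coord}. Let $t$ be the resulting coordinate divided by $\sigma$. It satisfies the bounds in (i), and
$$t\circ f_n-t=T\rho(f_n)+O(M^K),$$
because $T\rho(f_n)=\pm1$. In the rest of the proof, $C^K$ norms are computed in the coordinate $t$. In this coordinate, $\|\log Df^j\|_K\lesssim1$ for $|j|\leq q$.

Let $g=f^j+p$, with $|j|\leq q$, $p\in\Z$ and $|\rho(g)|\leq6\alpha_n$. By the Key Lemma, the derivatives of $t\circ g-t$ of orders $1$ to $K$ are $O(M^K)$. To find the value of this function, note that the invariance of $\mu$ (lifted to the line) gives
$$\int_x^{f_n(x)}(t\circ g-t)\,d\mu=\int_x^{g(x)}(t\circ f_n-t)\,d\mu .$$
The left side is $\rho(f_n)\,[t(g(x))-t(x)+O(M^K)]$, and the right side is $\rho(g)\,[T\rho(f_n)+O(M^K)]$. Therefore
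\begin{equation}\label{e-return}
\|t\circ g-t-T\rho(g)\|_K\lesssim M^K .
\end{equation}

For $0\leq i\leq q$, define $t_i$ on $f^i(W_3)+\Z$ by $t_i(f^i(x)+p)=t(x)+T(i\alpha+p)$. By (\ref{e-return}), $\|t_i-t_{i'}\|_K\lesssim M^K$ where both are defined. Choose a $1$-periodic function $0\leq\chi\leq1$ equal to $1$ on $W_1$, supported in $W_2+\Z$, and with $\|\chi\|_K\lesssim1$. Let
$$\pi_i=(\chi\circ f^{-i})\prod_{0\leq l<i}(1-\chi\circ f^{-l}).$$
By (D1), $\sum_{i<q}\pi_i=1$ and $\pi_q=0$, and each point lies in a bounded number of the sets $f^i(W_3)+\Z$. In particular, $\|\pi_i\|_K\lesssim1$. Now set
$$\tau=\sum_{i<q}\pi_i\,t_i,\qquad\tilde\tau=\tau\circ f^{-1}+T\alpha=\sum_{i<q}(\pi_i\circ f^{-1})\,t_{i+1}.$$
On the domain of any $t_i$, both functions differ from $t_i$ by $O(M^K)$ in $C^K$ norm. So for large $n$ they are diffeomorphisms satisfying (i), and $\tau(x+1)=\tau(x)+T$. The map $e=\tau\circ\tilde\tau^{-1}=\tau f\tau^{-1}R_{T\alpha}^{-1}$ satisfies $\|e-\id\|_K\lesssim M^K$. Finally, $\pi_{i+1}=(1-\chi)\,\pi_i\circ f^{-1}$ gives $\tau=\chi\,t_0+(1-\chi)\,\tilde\tau$, so that $e=\id$ outside $\tilde\tau(W_2+\Z)$. Adding a constant to $\tau$, we may assume that $\tau(x_0)=0$.
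\end{proof}

\begin{proof}[Proof of the smooth case in rank one]
Let $f$ be smooth, with irrational rotation number $\alpha$. Given $\eps>0$, let $F$ be provided by Proposition \ref{p-model} with $s=8r+10$. We will show that $F$ is a $C^r$ limit of smooth conjugates of $f$. As $\eps$ is arbitrary, this will conclude the proof.

We first claim that there is an integer $\Lambda\geq1$ such that
\begin{equation}\label{e-compare}
M_n(F)\geq M_n(f)^\Lambda\qquad\mbox{for all large }n.
\end{equation}
Put $\xi_n=-\log M_n(f)$, $\zeta_n=-\log\Sigma_n$ and $b_n=\log a_{n+2}$. By Proposition \ref{p-upper} in class $C^{s+4}$ and by Proposition \ref{p-model}, there is $C$ such that, for large $n$,
$$\xi_{n+1}\geq\xi_n+\min\{b_n,(s+2)\xi_n\}-C,\qquad\zeta_{n+1}\leq\zeta_n+s\min\{b_n,\zeta_n+n\}+C.$$
By (D4), $\xi_n$ is nondecreasing and $\xi_n\gtrsim n$. We check by induction, starting from a large $n$, that
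$$\zeta_n\leq B\,\xi_n+(s+1)Cn$$
for a large constant $B\geq s$. If $b_n\leq(s+2)\xi_n$, then $\zeta_{n+1}-\zeta_n\leq s(\xi_{n+1}-\xi_n)+(s+1)C$, and the bound propagates. Otherwise $\xi_{n+1}\geq(s+2)\xi_n$ and, since $B$ is large and $\xi_n\gtrsim n$,
$$\zeta_{n+1}\leq(s+1)\zeta_n+sn+C\leq(s+2)B\,\xi_n\leq B\,\xi_{n+1}.$$
Thus $\zeta_n\lesssim\xi_n$, which proves (\ref{e-compare}).

Now apply Lemma \ref{l-closing} to $f$ with $K=\Lambda r+1$, at any point. Apply it also to $F$ with $K=r+1$, at a point $x_0$ where the function $m_n$ of $F$ is maximal. Denote the resulting maps by $\tau_f,e_f$ and $\tau_F,e_F$. Then $h=\tau_F^{-1}\tau_f$ is a $C^{r+1}$ circle diffeomorphism, and
$$hfh^{-1}=(\tau_F^{-1}E\,\tau_F)\circ F,\qquad\mbox{where }E=e_f\,e_F^{-1}.$$
By (\ref{e-compare}), $\|E-\id\|_r\lesssim M_n(F)^r$. The map $\tau_F^{-1}E\,\tau_F$ is supported in the interval $W_L(x_0)$ associated to $F$, for some bounded $L$. On this interval, $\tau_F$ is the composition of a dilation of ratio $1/M_n(F)$ and a diffeomorphism that is bounded in $C^{r+1}$ together with its inverse. Hence
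$$\|hfh^{-1}-F\|_r\lesssim M_n(F)^{1-r}\,\|E-\id\|_r\lesssim M_n(F)\longrightarrow0.$$
It only remains to approximate $h$ by smooth diffeomorphisms.
\end{proof}

\subsection{Two lemmas on growth and on vector fields}

Fix generators $g_1,\ldots,g_d$ of $\Gamma$, and let $|g|$ denote the word length. We will use the two observations below twice each. The first is a variant of the quadratic bound of Polterovich and Sodin \cite{PS}.

\begin{itemize}
\item[(G1)] Let $A=\id\pm u$, with $u>0$ and $u\circ A\asymp u$. Suppose that $u\leq u_0$ and that $\sqrt u$ is $\lambda$-Lipschitz between $x$ and $A^b(x)$. Then $u^{-1/2}$ changes by $O(\lambda)$ at each step of the orbit. So the ratio of $u(x)$ and $u(A^b(x))$, in either order, is $\lesssim(1+b\lambda\sqrt{u_0})^2$.

\item[(G2)] The norm $\|Dg^j\|_k$ is bounded by a polynomial, depending only on $k$, in $\max_{0\leq i\leq j}\|Dg^i\|_0$ and $j\,\|\cN g\|_{k-1}$. This follows by induction from $D^2g^j=Dg^j\sum_{i<j}(\cN g\circ g^i)\,Dg^i$.
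\end{itemize}

\begin{lem}\label{l-growth}
For every $k$ there is $C_k$ such that $\|Dg\|_k\leq(2+|g|)^{C_k}$ for all $g\in\Gamma$.
\end{lem}

\begin{proof}
By the chain rule and (G2), it is enough to bound $Df^j$ polynomially in $j\geq1$, for a fixed $f$ of irrational rotation number. Let $0\leq b\leq a_{n+2}$. The points $f_{n+1}^i(x)$, $0\leq i\leq b$, lie in $W_1(x)$. By Lemma \ref{l-yoccoz}, the positive function $u=m_{n+1}\circ\ell_x/m_n(x)$ is bounded in $C^2$ on $\ell_x^{-1}(W_2(x))$. By (D3), (I3) and (G1),
$$Df_{n+1}^b(x)\asymp\frac{m_{n+1}(f_{n+1}^b(x))}{m_{n+1}(x)}\lesssim(1+b)^2 .$$
If $q_n\leq j<q_{n+1}$, write $j=\sum_{i\leq n}b_iq_i$ with $0\leq b_i\leq a_{i+1}$. Then $Df^j\leq C^{n+1}\prod_i(1+b_i)^2$. This is polynomial in $j$, because $n\lesssim\log(2j)$, $\ b_n\leq j$ and $\prod_{i<n}(1+a_{i+1})\leq2^nq_n$.
\end{proof}

The second lemma makes a positive vector field almost constant, by a conjugacy whose size does not depend on the minimum of the field. It is a quantitative relative of the results of \cite{EM} on flows with parabolic zeros. We write $\varphi_*X=(X\,D\varphi)\circ\varphi^{-1}$.

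\begin{lem}\label{l-field}
There is $C=C(r)$ such that the following holds for all small enough $\eps>0$. If $X>0$ is a smooth function on the circle with $\|X\|_{10r}\leq1$, then there is a smooth diffeomorphism $\varphi$, commuting with all the rotations that preserve $X$, such that
$$\|D\varphi^{\pm1}\|_{r+1}\leq\eps^{-C}\qquad\mbox{and}\qquad\|D(\varphi_*X)\|_{r-1}\leq\eps^{1/2}.$$
\end{lem}

\begin{proof}
Constants in this proof depend only on $r$. Let $l=8r$, $p=2\cdot l!$ and $Y=X+\eps^2$. Consider the smooth function
$$u=\Big(Y^{-p/l}+\sum_{j=1}^{l-1}\big(D^jY/Y\big)^{p/j}\Big)^{1/p},$$
which is the inverse of the scale at which $Y$ varies. We have $u\gtrsim1$ and $|D^jY|\lesssim Yu^j$ for $j\leq10r$. (For $j\geq l$, use $|D^jY|\leq1\leq Yu^l$.) Differentiating $u^p$, we deduce that $|D^ju|\lesssim u^{j+1}$ for $j\leq r+1$. By (I3), we also have $u\lesssim Y^{-1/2}\leq1/\eps$.

To estimate $\int u$, cut the circle into $O(\eps^{-2/l})$ intervals of length at most $\eps^{2/l}/2$. On each of them, let $P$ be a Taylor polynomial of $Y$ of degree $l-1$. Then $|Y-P|\leq Y/2$, and $|D^jY/Y|\lesssim|D^jP/P|+\eps^{-2j/l}$ for $j<l$. Moreover, $|D^jP/P|^{1/j}\leq\sum_\omega|x-\omega|^{-1}$, where $\omega$ runs over the complex roots of $P$. So on this interval
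$$u(x)\lesssim\eps^{-2/l}+\sum_\omega\min\{|x-\omega|^{-1},\eps^{-1}\},$$
and the integral of $u$ over it is $O(\log(1/\eps))$. Therefore $\int_{\clo}u\lesssim\eps^{-3/l}$.

Fix a smooth nondecreasing function $\phi$ with $\phi(z)=z$ for $z\leq1$ and $\phi(z)=2$ for $z\geq3$. Let
$$z=\frac{Xu}\eps,\qquad w=u\,\frac{\phi(z)}z,\qquad Z=\int_{\clo}w,\qquad\varphi(x)=\frac1Z\int_0^xw .$$
The rotations that preserve $X$ preserve $w$, hence commute with $\varphi$. Since $w\asymp\min\{u,\eps/X\}$, we have $\eps\lesssim w\lesssim u$ and $\eps\lesssim Z\lesssim\eps^{-3/l}$. As $\phi(z)/z$ has bounded derivatives, the polynomial bounds for $\varphi^{\pm1}$ follow.

Where $z>3$, the function $Xw=\eps\,\phi(z)$ is locally constant. Where $z<4$, we have $w\asymp u$ and $Yu=\eps z+\eps^2u\lesssim\eps$. Hence $|D^jz|\lesssim u^j$ and $|D^jw|\lesssim u^{j+1}$ there. So $(w^{-1}D)^j(Xw)=O(\eps)$ everywhere for $1\leq j\leq r$, and
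$$|D^j(\varphi_*X)|\circ\varphi=Z^{j-1}\,\big|(w^{-1}D)^j(Xw)\big|\lesssim\eps^{1-3r/l}=\eps^{5/8}. \qedhere$$
\end{proof}

\subsection{Groups of higher rank}

We first deal with groups containing short words that are extremely close to the identity.

\begin{prop}\label{p-flow}
Suppose that there are elements $\gamma_n\in\Gamma$, with lifts $\gamma_n>\id$, such that $\sigma_n=\max(\gamma_n-\id)$ tends to zero and $|\gamma_n|\leq\sigma_n^{-o(1)}$. Then $\Gamma$ has smooth conjugates that converge to rotations in the $C^r$ topology.
\end{prop}

\begin{proof}
All objects below depend on $n$, which we omit. A number is {\em moderate} if its absolute value is at most $\sigma^{-o(1)}$. A function is moderate if each of its $C^k$ norms is, and it is {\em negligible} if it is $\sigma$ times a moderate function. A diffeomorphism $h$ is moderate if $Dh$ and $1/Dh$ are; this is stable under composition and inversion. By (I2), a moderate function of $C^0$ norm at most $\sigma^{1-o(1)}$ is negligible. By Lemma \ref{l-growth}, words of moderate length are moderate. In particular,
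$$\gamma=\id+\sigma X,\qquad\mbox{with $X>0$ moderate and }\max X=1 .$$

\noindent{\em Step 1: if $\nu\sigma$ is moderate, then so is $\gamma^\nu$.} We may assume $\nu\geq0$. By (I3), $\sqrt{\sigma X}$ is $\sigma^{1/2-o(1)}$-Lipschitz. By (G1), the ratio $X\circ\gamma^\nu/X$ and its inverse have moderate suprema. The variation of $\log D\gamma^\nu$ on $[x,\gamma(x)]$ is at most $\nu\sigma\|\cN\gamma\|_0=o(1)$, so $D\gamma^\nu\asymp X\circ\gamma^\nu/X$. Since $\nu\,\cN\gamma$ is moderate, (G2) controls the higher derivatives.

\medskip

\noindent{\em Step 2: there are integers $Q\geq1$, $P_j$ and $\nu_j$, with $Q$ and $\nu_j\sigma$ moderate, such that}
\begin{equation}\label{e-approx}
0\leq\rho(g_j)-P_j/Q-\nu_j\,\rho(\gamma)\leq\rho(\gamma),\qquad1\leq j\leq d .
\end{equation}
Fix $\delta>0$, and let $N=\lceil\sigma^{-\delta}\rceil$. Choose $x_*$ with $X(x_*)=1$. Commutativity gives $X\circ g\geq X\min Dg$ for all $g\in\Gamma$. So by Lemma \ref{l-growth}, the points $g_j^i(x_*)$, $0\leq i\leq N$, lie in $\{X\geq\eta\}$, where $\eta=N^{-C}$ and $C$ is an integer independent of $\delta$.

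Let $l=2C$. Cut the circle into $O((\|X\|_l/\eta)^{1/l})$ intervals, on each of which $X$ is within $\eta/4$ of a polynomial of degree less than $l$. Looking at the sets where these polynomials are at least $3\eta/4$, we cover $\{X\geq\eta\}$ by at most $N^{1/2}\sigma^{-o(1)}<N$ intervals on which $X\geq\eta/2$. Each of these has $\mu$-measure at most $(1+2/(\eta\sigma))\,\rho(\gamma)$, and one of them contains two of the points $g_j^i(x_*)$. So for some $1\leq Q_j\leq N$, the distance from $Q_j\,\rho(g_j)$ to $\Z$ is at most $3N^C\sigma^{-1}\rho(\gamma)$. Letting $\delta$ tend to zero slowly with $n$ and taking $Q=Q_1\cdots Q_d$, we obtain (\ref{e-approx}).

\medskip

\noindent{\em Step 3: averaging.} Let $b_j=g_j\gamma^{-\nu_j}$. By Step 1, the maps $b_j^i=g_j^i\gamma^{-i\nu_j}$, $0\leq i\leq Q$, are moderate, uniformly in $i$. By (\ref{e-approx}), $\id\leq b_j^Q-P_j\leq\gamma^Q$, so $b_j^Q-\id-P_j$ is negligible. Herman's average
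$$h=\frac1{Q^d}\sum_{0\leq i_1,\ldots,i_d<Q}b_1^{i_1}\cdots b_d^{i_d}$$
is a moderate circle diffeomorphism, and $h\circ b_j-h-P_j/Q$ is negligible, by telescoping. After conjugating by $h$, we may thus assume that $b_j-R_{P_j/Q}$ is negligible. We still have $\gamma=\id+\sigma X$, for a new moderate function $X>0$.

The relation $b_j\gamma=\gamma b_j$ reads $X\circ b_j=X\int_0^1Db_j\circ(\id+\theta\sigma X)\,d\theta$. Hence $X\circ R_{P_j/Q}-X$ is negligible. Let $\bar X>0$ be the average of $X$ under the group generated by the rotations $R_{P_j/Q}$. As this group has order at most $Q$, the function $X-\bar X$ is negligible.

\medskip

\noindent{\em Step 4: conclusion.} Apply Lemma \ref{l-field} to $\bar X/\|\bar X\|_{10r}$ with $\eps=\sigma^c$, where $c>0$ is small in terms of $r$. The resulting $\varphi$ commutes with the $R_{P_j/Q}$, and $\|D\varphi^{\pm1}\|_{r+1}\leq\sigma^{-cC(r)}$. By Taylor's formula, for large $n$,
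$$\|\varphi\,b_j\varphi^{-1}-R_{P_j/Q}\|_r\leq\sigma^{1/2},\qquad\|\varphi\,\gamma\,\varphi^{-1}-\id-\sigma\,\varphi_*\bar X\|_r\leq\sigma^{3/2}.$$
Since $\|D(\varphi_*\bar X)\|_{r-1}\leq\sigma^{c/2-o(1)}$, the map $A=\varphi\gamma\varphi^{-1}$ satisfies $\|\log DA^{\pm1}\|_{r-1}\leq\sigma^{1+c/3}$. An induction on the order in the formula $\log DA^\nu=\sum_{i<\nu}\log DA\circ A^i$ shows that $\|\log DA^\nu\|_{r-1}\lesssim|\nu|\sigma^{1+c/3}$ as long as $|\nu|\sigma^{1+c/3}\leq1$. For $\nu=\nu_j$, this bound tends to zero. Therefore $\varphi\,g_j\varphi^{-1}=(\varphi\,b_j\varphi^{-1})A^{\nu_j}$ converges to $R_{\rho(g_j)}$ in the $C^r$ topology.
\end{proof}

\begin{proof}[Proof of the smooth case in rank at least two]
We may assume that $1$, $\rho(g_1)$ and $\rho(g_2)$ are rationally independent. We use the notation of \S\ref{s-key} for $f=g_1$, and we put $q=q_{n+1}$ and $\kappa=q^{-1/3}$. By Dirichlet's principle, there is a word $\gamma$ in $g_1^{\pm1},g_2^{\pm1}$, of length $N\leq2q^{2/3}$, with a lift such that $0<\rho(\gamma)\leq q^{-4/3}$. Let $\gamma^{(0)}=\id,\gamma^{(1)},\ldots,\gamma^{(N)}=\gamma$ be its partial products. Since $\mu$ is invariant and $\int m_n\,d\mu<1/q$, there is a point $x$ such that
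$$\sum_{i<N}m_n(\gamma^{(i)}(x))\leq2\kappa .$$
As $\gamma^{(i)}(W_L(x))=W_L(\gamma^{(i)}(x))$, these intervals have total length $O(\kappa)$. Hence $D\gamma^{(i)}\asymp m_n(\gamma^{(i)}(x))/m_n(x)$ on $W_L(x)$, and $\sum_{i<N}D\gamma^{(i)}\lesssim\kappa/m_n(x)$ there. Now $\cN\gamma^{(j)}$ is a sum over $i<j$ of terms $(\cN g\circ\gamma^{(i)})\,D\gamma^{(i)}$, where $g\in\{g_1^{\pm1},g_2^{\pm1}\}$. Differentiating, we get by induction on $k\geq1$ that
$$|D^k\log D\gamma^{(j)}|\lesssim(\kappa/m_n(x))^k\quad\mbox{on }W_L(x).$$
So the positive function $u=\ell_x^{-1}\gamma\,\ell_x-\id$ satisfies $|D^ku|\lesssim\kappa^{k-1}$ on $\ell_x^{-1}(W_L(x))$, for each $k\geq2$.

Let $\eta$ be the minimum of $u$ on $\ell_x^{-1}(I_n(x))$. Since $I_n(x)$ contains $\lfloor\alpha_n/\rho(\gamma)\rfloor$ consecutive fundamental domains of $\gamma$, we have $\eta\lesssim\kappa$. Since $\gamma$ commutes with $f_n$, (D2) gives $(\gamma-\id)\circ f_n\asymp\gamma-\id$. Thus $u\gtrsim\eta$ on $\ell_x^{-1}(W_{k+1}(x))$, and $u\lesssim\eta$ at $k$ points of this interval at mutual distances $\gtrsim1$. By (I1), $\|u\|_k\lesssim\eta+\kappa^{k-1}$ there.

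Bounds of this form are preserved under conjugacy by diffeomorphisms $\varphi$ with $\|\log D\varphi\|_k\lesssim1$. So we may pass to the coordinate $y$ of Lemma \ref{l-coord}, and then use $\gamma=f^i\gamma f^{-i}$, $0\leq i<q$, to cover the circle. We obtain, on the whole line and in the coordinate $y$,
\begin{equation}\label{e-global}
\gamma-\id\gtrsim\eta,\qquad\|\gamma-\id\|_k\lesssim\eta+\kappa^{k-1}\quad\mbox{for every }k\geq2.
\end{equation}
There are now two cases as $n\to\infty$.

Suppose first that $\log(1/\eta)/\log q\to\infty$. By (\ref{e-global}), $\max(\gamma-\id)$ is eventually smaller than any fixed negative power of $q$. This is also true in the original coordinate, since $Dy\geq1$. As $|\gamma|\leq2q^{2/3}$, Proposition \ref{p-flow} applies.

Otherwise, $\eta\geq q^{-B}$ for some $B$ along a subsequence. Taking $k$ large in (\ref{e-global}), we get $\gamma=\id+\eta\,v$ in the coordinate $y$, where $v\asymp1$ is bounded in every $C^k$ norm. By Lemma \ref{l-coord}, the Key Lemma applies to $A=\gamma$ and to the generators $g_j$; we take $K=3r$. The resulting coordinate $t\circ y$ identifies $\clo$ with a circle of length $T\asymp q$. So $h=(t\circ y)/T$ is a smooth diffeomorphism of $\clo$, and
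$$\|D(hg_jh^{-1})-1\|_{r-1}\lesssim q^{r-1}\eta^{3r}\lesssim1/q\longrightarrow0 .$$
This completes the proof of the smooth case, and hence that of the Main Theorem.
\end{proof}

Two questions remain open.

\begin{question}
For $r=2$ or $r=\infty$, can the sequence of conjugates in the Main Theorem be replaced by a continuous path?
\end{question}

\begin{question}
For $3\leq r<\infty$, Theorem 1 shows that some loss of regularity is unavoidable. Is every $C^{r+1}$ circle diffeomorphism with irrational rotation number $C^r$ almost reducible?
\end{question}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{Be} M. Benhenda. Circle diffeomorphisms: quasi-reducibility and commuting diffeomorphisms. {\em Nonlinearity} {\bf 25} (2012).

\bibitem{BE} C. Bonatti and H. Eynard-Bontemps. Connectedness of the space of smooth actions of $\Z^n$ on the interval. {\em Ergodic Theory Dynam. Systems} {\bf 36} (2016); arXiv:1209.1601.

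\bibitem{DY} R. Douady and J.-C. Yoccoz. Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes. {\em Regul. Chaotic Dyn.} {\bf 4} (1999).

\bibitem{EM} H. Eynard-Bontemps and E. Militon. Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds. arXiv:2507.13770.

\bibitem{EN} H. Eynard-Bontemps and A. Navas. The space of $C^{1+ac}$ actions of $\Z^d$ on a one-dimensional manifold is path-connected. arXiv:2306.17731.

\bibitem{EN26} H. Eynard-Bontemps and A. Navas. How (not) to prove (un)distortion for diffeomorphisms of one-manifolds. arXiv:2607.04001.

\bibitem{FK} B. Fayad and K. Khanin. Smooth linearization of commuting circle diffeomorphisms. {\em Ann. of Math.} {\bf 170} (2009).

\bibitem{FKr} B. Fayad and R. Krikorian. Some questions around quasi-periodic dynamics. arXiv:1809.10375.

\bibitem{He} M. Herman. Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations. {\em Publ. Math. IH\'ES} {\bf 49} (1979).

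\bibitem{KH} A. Katok and B. Hasselblatt. {\em Introduction to the modern theory of dynamical systems.} Cambridge Univ. Press (1995).

\bibitem{KO} Y. Katznelson and D. Ornstein. The differentiability of the conjugation of certain diffeomorphisms of the circle. {\em Ergodic Theory Dynam. Systems} {\bf 9} (1989).

\bibitem{KT} K. Khanin and A. Teplinsky. Herman's theory revisited. {\em Invent. Math.} {\bf 178} (2009).

\bibitem{Na14} A. Navas. Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$. {\em Compos. Math.} {\bf 150} (2014).

\bibitem{Na18} A. Navas. Group actions on 1-manifolds: a list of very concrete open questions. {\em Proceedings of the ICM}, Rio de Janeiro (2018).

\bibitem{Na23} A. Navas. On conjugates and the asymptotic distortion of 1-dimensional $C^{1+bv}$ diffeomorphisms. {\em Int. Math. Res. Not.} (2023); arXiv preprint (2018).

\bibitem{NT} A. Navas and M. Triestino. On the invariant distributions of $C^2$ circle diffeomorphisms of irrational rotation number. {\em Math. Z.} {\bf 274} (2013).

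\bibitem{PS} L. Polterovich and M. Sodin. A growth gap for diffeomorphisms of the interval. {\em J. Anal. Math.} {\bf 92} (2004).

\bibitem{Yo84} J.-C. Yoccoz. Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 17} (1984).

\bibitem{Yo95} J.-C. Yoccoz. Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle. {\em Ast\'erisque} {\bf 231} (1995).

\end{thebibliography}
\end{footnotesize}

\end{document}
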